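\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dP}{\mathrm{P}}
\newcommand{\dQ}{\mathrm{Q}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\allowdisplaybreaks

\begin{document}
\title{Parallel Repetition of Entangled Games using a Polynomial Change of Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A parallel repetition theorem for a two-player game of entangled value $1-\ep$ bounds the probability of winning $n$ copies by $\exp(-\Omega(\ep^c n))$. The smallest gap exponent $c$ known for general games is $3$, and $c\ge2$ is necessary. We apply a change of measure method, resembling that of Tyagi and Watanabe, to this problem. Instead of conditioning on success, we multiply the amplitude of each outcome by a Chebyshev polynomial in the number of copies lost, and we charge the resulting violation of locality to the factorization norm of that polynomial. For projection games we obtain $c=2$ with no dependence on the alphabets, which settles the exponent for this class. For all games we obtain $c=5/2$; whether $c=2$ holds in general remains open. The same proof lowers the exponent in the threshold theorem from $5$ to $7/2$, and from $3$ to $5/2$ when the question distribution is fixed.
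\end{abstract}

\section{Introduction}
In a two-player game, a referee sends correlated questions to two players who cannot communicate, and then accepts or rejects their answers. A parallel repetition theorem is a strong converse for such a game: if one copy is lost with probability at least $\ep$, then $n$ simultaneous copies are all won with exponentially small probability. For classical players this was proved by Raz~\cite{Raz98}. Holenstein~\cite{Hol09} obtained a decay rate of order $\ep^3$ divided by the answer length, and Rao~\cite{Rao11} obtained the rate $\ep^2$ for projection games.

For players who share entanglement, exponential decay was first shown for special classes. Kempe, Regev and Toner~\cite{KRT10} proved a rate of order $\ep^2$ for unique games. Dinur, Steurer and Vidick~\cite{DSV15} proved an alphabet-independent rate $\ep^{12}$ for projection games. Chung, Wu and Yuen~\cite{CWY15} reached the exponent $3/2$ for independent questions. For general games only polynomial decay was available~\cite{Yue16} until 2026, when exponential decay was established in~\cite{OAI26a}. Song~\cite{Song26} then lowered the gap exponent to three; see also Jain~\cite{Jain26} for an approach through conditional relative entropy. A threshold theorem, which bounds the probability of winning a fraction of the copies exceeding the value by $\delta$, appears in~\cite{OAI26b}. Its rate is of order $\delta^5$ in general and $\delta^3$ for each fixed question distribution. In the other direction, Kempe and Regev~\cite{KR10} gave unique games whose rate is $O(\ep^2)$. To our knowledge, no exponent below three was known for general games, and the optimal exponent was unknown even for projection games.

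In this paper we approach the exponent through an argument that resembles the recipe of Tyagi and Watanabe~\cite{TW20}, which builds on Gu and Effros~\cite{GE09} and Oohama~\cite{Ooh18}. The recipe has two steps. One first passes to a measure under which the code makes no error. The Markov constraints broken by this passage are then replaced with soft penalties, and the penalties are single-letterized. In a game, the hard constraint is that the shared state is prepared before the questions arrive. Our soft version allows the state to depend on both questions, provided that each player can describe it approximately.

The gain comes from the choice of the new measure, and the following outline, with constants suppressed, shows how. Let $T$ be the fraction of copies lost and let $s$ be the answer length. Reweight the outcomes by $\phi(T)^2$, where $\phi$ is a polynomial of degree $\ell$ with coefficients of size $e^{O(\ell)}$. We shall see that this costs a penalty of about $\ell s/n$ per copy, and that a penalty below $\ep^2$ can be removed at little loss. So we can afford
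\[
\ell\approx \ep^2 n/s,
\]
and no such reweighting can bring the mean of $T$ far below $\ep$. The power $\phi(T)=(1-T)^\ell$, which corresponds to checking $\ell$ random copies, favors $T=0$ over $T\ge\ep/2$ by a factor $e^{\ell\ep}$. This limits the probability of $T=0$ to $e^{-\ell\ep}$ and reproduces the cubic rate. A Chebyshev polynomial of the same degree achieves the factor $e^{\ell\sqrt\ep}$. It takes negative values, so it is not the acceptance probability of any test, but it is a legitimate amplitude.

Our first result, Corollary~\ref{c:general}, is that every game with answer sets $\mathcal A,\mathcal B$ and entangled value $\omega^*(G)=1-\ep$ satisfies
\begin{equation}\label{e:main1}
\omega^*(G^n)\le\exp\left(-\Omega\left(\frac{\ep^{5/2}\,n}{1+\ln\min\{|\mathcal A|,|\mathcal B|\}}\right)\right).
\end{equation}
Our second result, Corollary~\ref{c:projection}, is that every projection game satisfies
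\begin{equation}\label{e:main2}
\omega^*(G^n)\le\exp\big(-\Omega(\ep^2n)\big),
\end{equation}
which is optimal by~\cite{KR10}. Both are special cases of threshold theorems. For general games, \eqref{e:main1} breaks the cubic barrier but falls short of the lower bound of two.

Several ingredients come from earlier work. The resolvent purification and its entropy inequality are those of~\cite{OAI26a}. The overlapping sets of revealed questions follow Braverman and Garg~\cite{BG15}. The removal of the penalty is a form of the quantum correlated sampling of~\cite{DSV15}, with smooth labels as in~\cite{Song26}. The closest precedent for our square-root saving is~\cite{CWY15}, where a quantum search protocol locates a lost copy in a game with independent questions. Chebyshev filters play a similar role in proofs of area laws~\cite{AKLV13}. What is new here is Theorem~\ref{t:single}, which handles an arbitrary signed filter and arbitrarily correlated questions at a cost governed by the factorization norm. Tyagi and Watanabe themselves applied their recipe to nonsignaling players~\cite{TW19}, a setting with no shared state to prepare. We prove everything that we use, apart from Hoeffding's inequalities and standard properties of divergence.

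Section~\ref{s:tools} collects the tools. General games are treated in Section~\ref{s:general} and projection games in Section~\ref{s:projection}. Section~\ref{s:discussion} describes what remains open, and the Appendix shows how the penalty is removed.

\paragraph*{Notation} All alphabets are finite and logarithms are natural. We write $D(\cdot\|\cdot)$ for the KL divergence and $X_I=(X_j:j\in I)$. For a matrix, $\|\cdot\|$ is the Frobenius norm, and a \emph{unit} matrix has norm one. We identify a bipartite pure state with a unit matrix $\Psi$. Alice acts on the left and Bob on the right, so measurement operators $\sA$ and $\sB$ have joint probability $\tr(\Psi^\dagger\sA\Psi\sB)$. This is the usual convention with Bob's operators transposed.

\section{Technical Tools}\label{s:tools}
We need three tools. The first supplies the new measure, the second single-letterizes the penalty, and the third compares a sample with its population.

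For a real function $\phi(u,v)$ on a finite product set, the \emph{factorization norm} $\gamma_2(\phi)$ is the least $c$ such that $\phi(u,v)=\langle\alpha_u,\beta_v\rangle$ for real vectors of length at most $\sqrt c$ (cf.~\cite{LS09}). It is homogeneous, it dominates $\max|\phi|$, and $\gamma_2(1)=1$. Direct sums and tensor products of the vectors give
\begin{equation}\label{e:algebra}
\gamma_2(\phi+\phi')\le\gamma_2(\phi)+\gamma_2(\phi'),\qquad
\gamma_2(\phi\phi')\le\gamma_2(\phi)\gamma_2(\phi').
\end{equation}

\begin{proposition}\label{p:cheb}
Let $f(u,v)$ take values in $[0,1]$ and satisfy $\gamma_2(f)\le\gamma$, where $\gamma\ge1$. Put $s=\ln(7\gamma)$. Given $0\le b<b+g\le1$ and an integer $\ell\ge0$, there is a function $\phi$ with $\gamma_2(\phi)\le1$ such that
\[
|\phi|\le e^{-\ell s}\ \text{ where } f\le b,\qquad
\phi\ge\tfrac12e^{\ell\sqrt g-\ell s}\ \text{ where } f\ge b+g.
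\]
\end{proposition}
\begin{proof}
Let $\xi=2f+1-2b$, so that $\gamma_2(\xi)\le3\gamma$. The Chebyshev polynomials satisfy $q_0=1$, $q_1(\xi)=\xi$ and $q_{j+1}=2\xi q_j-q_{j-1}$. By \eqref{e:algebra} and induction, $\gamma_2(q_\ell(\xi))\le(7\gamma)^\ell$. Take $\phi=e^{-\ell s}q_\ell(\xi)$.

Where $f\le b$ we have $\xi\in[-1,1]$, so $|q_\ell(\xi)|\le1$. Where $f\ge b+g$ we have $\xi\ge1+2g$, so
\[
q_\ell(\xi)\ge\tfrac12\big(\xi+\sqrt{\xi^2-1}\big)^\ell\ge\tfrac12(1+2\sqrt g)^\ell\ge\tfrac12e^{\ell\sqrt g}.\qedhere
\]
\end{proof}

The second tool is a square root of a positive operator that behaves well under averaging~\cite{OAI26a}. For $F\ge0$ on a finite-dimensional space $\mathcal H$, define $\Gamma(F):\mathcal H\to L^2((0,\infty);\mathcal H)$ by
\[
(\Gamma(F)v)(t)=F(F+t)^{-1}v.
\]
Integrating on each eigenspace gives $\Gamma(F)^\dagger\Gamma(F)=F$. Let $\eta(z)=z\ln z$, with $\eta(0)=0$.

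\begin{proposition}\label{p:resolvent}
Let $F\ge0$ be a random operator with finitely many values and mean $\bar F$. Then
\[
\E\big[(\Gamma(F)-\Gamma(\bar F))^\dagger(\Gamma(F)-\Gamma(\bar F))\big]\le\E[\eta(F)]-\eta(\bar F).
\]
\end{proposition}
\begin{proof}
Fix $t>0$ and write $R=(F+t)^{-1}$, $\bar R=(\bar F+t)^{-1}$ and $H=F-\bar F$. The difference of the two maps at $t$ is $t(\bar R-R)=tRH\bar R$. Since $tR^2\le R$,
\[
(tRH\bar R)^\dagger(tRH\bar R)\le t\bar RHRH\bar R=t(R-\bar R+\bar RH\bar R).
\]
The last expression has mean $t(\E R-\bar R)$. Its integral over $t$ is $\E[\eta(F)]-\eta(\bar F)$, because
\[
\eta(z)=\int_0^\infty\Big(\frac z{1+t}-1+\frac t{z+t}\Big)dt\qquad(z\ge0).\qedhere
\]
\end{proof}

We also note that if $F=\sum_aF_a$ with $F_a\ge0$, then there is a measurement (POVM) $\{\sM_a\}$ with
\begin{equation}\label{e:povm}
\Gamma(F)^\dagger\sM_a\Gamma(F)=F_a.
\end{equation}
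Indeed, write $\Gamma(F)=OF^{1/2}$ with $O$ isometric on the support of $F$. Take $\sM_a=OF^{-1/2}F_aF^{-1/2}O^\dagger$, and add $1-OO^\dagger$ to one of these operators.

The third tool is the validity of Chernoff bounds for sampling without replacement~\cite{Hoe63}. If $n$ bits have average $T>0$, and $T_S$ is their average over a uniformly random set $S$ of size $n/2$, then for $d>0$,
\begin{equation}\label{e:hoeffding}
\Pr(T_S\ge T+d)\le e^{-nd^2},\qquad \Pr(T_S\le T-d)\le e^{-nd^2/(4T)}.
\end{equation}

\section{General Games}\label{s:general}
A game $G$ consists of a distribution $\mu$ on $\mathcal X\times\mathcal Y$ and predicates $V_{xy}:\mathcal A\times\mathcal B\to\{0,1\}$. We discard questions of probability zero. A strategy consists of a finite unit matrix $\Psi$ and measurements $\{\sM^x_a\}$ and $\{\sN^y_b\}$. For a matrix $Z$ of the same size, put
\[
L_{xy}(Z)=\sum_{a,b:\,V_{xy}(a,b)=0}\tr(Z^\dagger\sM^x_aZ\sN^y_b).
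\]
This is a positive semidefinite quadratic form bounded by $\|Z\|^2$, so
\begin{equation}\label{e:seminorm}
\sqrt{L_{xy}(Z')}\le\sqrt{L_{xy}(Z)}+\|Z-Z'\|.
\end{equation}
The gap $\ep=1-\omega^*(G)$ is the infimum of $\E_\mu L_{xy}(\Psi)$ over all strategies, and we assume $\ep>0$. In $G^n$ the question pairs are drawn from $\mu^n$, and each player may measure jointly across the copies.

Two further parameters of $G$ enter our bounds. The first is
\[
\gamma=\max\Big\{1,\ \max_{x,y}\gamma_2(V_{xy})\Big\},\qquad s=\ln(7\gamma).
\]
Pairing the rows or the columns of $V_{xy}$ with standard basis vectors shows that $\gamma^2\le\min\{|\mathcal A|,|\mathcal B|\}$.

For the second, let $C$ be the connected component containing the edge $(X,Y)\sim\mu$ in the support graph of $\mu$. Each player knows $C$. Let $\rho\ge0$ be the least number such that
\begin{equation}\label{e:rho}
\E\big[\E[f(X)|Y]^2\big]\le\rho^2\,\E[f(X)^2]\quad\text{whenever }\E[f(X)|C]=0.
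\end{equation}
We have $\rho<1$, since a function whose norm is preserved by conditioning on $Y$ is constant on components.

We now relax the requirement that the state be independent of the questions. A \emph{soft strategy} consists of measurements as above, matrices $Z_{xy}$, and unit matrices $U_x$ and $W_y$, all of the same finite size. Its \emph{loss} and \emph{penalty} are
\[
\lambda=\E_\mu L_{xy}(Z_{xy}),\qquad
h=\max\big\{\E_\mu\|Z_{xy}-U_x\|^2,\ \E_\mu\|Z_{xy}-W_y\|^2\big\}.
\]
Ordinary strategies have penalty zero. The next proposition, proved in the Appendix, gives the price of beating them.

\begin{proposition}\label{p:round}
Let $0<\delta\le\ep$ and $\nu=\max\{\delta,1-\rho^2\}$. Every soft strategy with $\lambda\le\ep-\delta/2$ has
\[
h\ge10^{-5}\,\nu\delta^2/\ep.
\]
\end{proposition}

\begin{remark}
It follows that $\ep=\sup_{\alpha>0}\inf\,(\lambda+\alpha h)$, with the infimum over soft strategies. This is the counterpart of the variational formulae in~\cite{TW20}. We use the quantitative form because it determines the exponent.
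\end{remark}

Next we describe the change of measure. Let $n$ be a multiple of four, and fix a strategy $(\Psi,\sA^{x^n}_{a^n},\sB^{y^n}_{b^n})$ for $G^n$. Let $\dP$ be the joint law of the questions, the answers, and an independent uniformly random set $S\subset[n]$ of size $n/2$. Denote by $T$, $T_S$ and $T'$ the fractions of copies lost in $[n]$, in $S$ and outside $S$, respectively.

A \emph{filter} assigns to each $(S,x_S,y_S)$ a real function $\phi(a_S,b_S)$ with $\gamma_2(\phi)\le1$. If $p=\E_\dP[\phi^2]>0$, the filter defines the measure
\begin{equation}\label{e:tilt}
\dQ=\phi^2\,\dP/p .
\end{equation}
Since $|\phi|\le1$, we have $D(\dQ\|\dP)\le\ln(1/p)$. Our main technical result says that the penalty is at most a constant times the same quantity per copy.

\begin{theorem}\label{t:single}
For every strategy for $G^n$ and every filter with $p>0$, there is a soft strategy for $G$ with
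\[
\lambda=\E_\dQ[T'],\qquad h\le\frac{30\,(1+\ln(1/p))}{n}.
\]
\end{theorem}

Together with a Chebyshev filter, this yields the threshold theorem.

\begin{corollary}\label{c:general}
Let $0<\delta\le\ep$ and $\nu=\max\{\delta,1-\rho^2\}$. For every $n\ge1$, every strategy for $G^n$ wins at least $(\omega^*(G)+\delta)n$ copies with probability at most
\[
\exp\left(-10^{-9}\,\frac{\nu\,\delta^{5/2}}{\ep\,s}\,n\right).
\]
In particular, $\omega^*(G^n)\le\exp(-10^{-9}\ep^{5/2}n/s)$.
\end{corollary}

Using $\nu\ge\delta$ and $\ep\le1$ gives a rate of order $\delta^{7/2}/s$ for all games. Using $\nu\ge1-\rho^2$ gives a rate of order $\delta^{5/2}/s$ for each fixed $\mu$.

\paragraph*{Proof of Corollary~\ref{c:general}}
The event to be bounded is $\mathcal E=\{T\le\ep-\delta\}$. Put
\[
t_1=\ep-\tfrac{15}{16}\delta,\qquad t_2=\ep-\tfrac34\delta,\qquad \kappa=10^{-7}\nu\delta^2/\ep .
\]
Suppose first that $n$ is a multiple of four and is large in terms of $G$ and $\delta$. For fixed $(S,x_S,y_S)$, the function $f=1-T_S$ of $(a_S,b_S)$ is an average of predicates. With $b=1-t_2$ and $g=3\delta/16$, it satisfies
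\begin{equation}\label{e:f}
0\le f\le1,\qquad\gamma_2(f)\le\gamma,\qquad f\le b\ \text{ if }T_S>t_2,\qquad f\ge b+g\ \text{ if }T_S\le t_1 .
\end{equation}
Let $\phi$ be the filter given by Proposition~\ref{p:cheb} for $\ell=\lfloor\kappa n/(4s)\rfloor$. Assume, for a contradiction, that $\dP(\mathcal E)\ge e^{-\ell\sqrt g}$.

By the first bound in \eqref{e:hoeffding}, $\dP(T_S\le t_1|\mathcal E)\ge1/2$. Hence
\begin{equation}\label{e:p}
p\ge\tfrac12\dP(\mathcal E)\cdot\tfrac14e^{2\ell\sqrt g-2\ell s}\ge\tfrac18e^{\ell\sqrt g-2\ell s}\ge\tfrac18e^{-\kappa n/2}.
\end{equation}
It follows that few copies in $S$ are lost under the new measure:
\[
\dQ(T_S>t_2)\le e^{-2\ell s}/p\le8e^{-\ell\sqrt g}.
\]

To pass to the copies outside $S$, consider $\mathcal D=\{T_S\le t_2,\ T'\ge t_2+\delta/8\}$. Since $T=(T_S+T')/2$ and $t_2\le\ep$, on $\mathcal D$ we have $T_S\le T-d$, where $d=\max\{\delta/16,\,T-\ep\}$. Moreover,
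\[
\frac{d^2}{T}\ge\frac{d^2}{\ep+d}\ge\frac{\delta^2}{272\,\ep}.
\]
Conditioning on the set of lost copies and applying the second bound in \eqref{e:hoeffding}, we get $\dP(\mathcal D)\le\exp(-n\delta^2/(1088\ep))$. By \eqref{e:p} and $\nu\le1$, the probability $\dQ(\mathcal D)\le\dP(\mathcal D)/p$ tends to zero with $n$. Therefore, for large $n$,
\[
\E_\dQ[T']\le t_2+\delta/8+\dQ(T_S>t_2)+\dQ(\mathcal D)\le\ep-\delta/2 .
\]
Theorem~\ref{t:single} and Proposition~\ref{p:round} now give $1+\ln(1/p)\ge\kappa n$. This contradicts \eqref{e:p} for large $n$, so $\dP(\mathcal E)<e^{-\ell\sqrt g}$.

Now let $n$ be arbitrary. Playing the given strategy independently on $4r$ blocks produces a strategy for $G^{4rn}$ that meets the threshold with probability at least $\dP(\mathcal E)^{4r}$. Applying the bound just proved and letting $r\to\infty$, we obtain
\begin{equation}\label{e:final}
\dP(\mathcal E)\le\exp\big(-\kappa\sqrt g\,n/(4s)\big).
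\end{equation}
Substituting $g=3\delta/16$ proves the first claim, and $\delta=\ep$ gives the second. \qed

\paragraph*{Proof of Theorem~\ref{t:single}}
We first express the filter through local operators. Write $\phi=\langle\alpha,\beta\rangle$, where $\alpha$ depends on $(S,x_S,y_S,a_S)$, $\beta$ depends on $(S,x_S,y_S,b_S)$, and both lie in the unit ball of a fixed space $\mathbb R^r$. Define
\[
F=\sum_{a^n}\sA^{X^n}_{a^n}\otimes\alpha\alpha^{\mathsf T},\qquad
K=\sum_{b^n}\sB^{Y^n}_{b^n}\otimes\beta\beta^{\mathsf T},\qquad
\Phi=\Psi\otimes1_r .
\]
Thus $F$ is a function of $(S,X^n,Y_S)$ and $K$ is a function of $(S,Y^n,X_S)$. Although $\Phi$ is not a unit matrix, we have
\begin{equation}\label{e:bounds}
0\le F\le1,\qquad0\le K\le1,\qquad\tr(\Phi^\dagger F\Phi)\le1,\qquad\tr(\Phi^\dagger\Phi K)\le1 .
\end{equation}
Also,
\begin{equation}\label{e:term}
\tr\big(\Phi^\dagger(\sA\otimes\alpha\alpha^{\mathsf T})\Phi(\sB\otimes\beta\beta^{\mathsf T})\big)=\tr(\Psi^\dagger\sA\Psi\sB)\,\langle\alpha,\beta\rangle^2 .
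\end{equation}

For disjoint sets $I,J\subset[n]\setminus S$, let $F_I$ be the average of $F$ when each $X_j$, $j\in I$, is redrawn independently from $\mu(\cdot|Y_j)$. Let $K_J$ be the average of $K$ when each $Y_j$, $j\in J$, is redrawn from $\mu(\cdot|X_j)$. These averages also satisfy \eqref{e:bounds}. Given $(S,X_{I^c},Y_{J^c})$, the blocks $X_I$ and $Y_J$ are independent under $\dP$ and have exactly these laws. So \eqref{e:term} gives
\begin{equation}\label{e:weight}
\E\tr(\Phi^\dagger F_I\Phi K_J)=p
\end{equation}
for any choice of $I$ and $J$ that is independent of the questions given $S$. Here and below, unmarked expectations are under $\dP$.

We now construct the soft strategy. Given $S$, draw two sizes independently and uniformly from $\{0,\dots,n/4-1\}$. Then draw, uniformly, disjoint subsets $I,J$ of these sizes and a further index $i$, all outside $S$. We extend $\dQ$ to these variables by \eqref{e:tilt}. Let
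\[
\Omega=\big(S,I,J,i,\ X_{(I\cup\{i\})^c},\ Y_{(J\cup\{i\})^c}\big).
\]
Under $\dP$, the pair $(X_i,Y_i)$ has law $\mu$ and is independent of $\Omega$. The operators $F_I$ and $K_{J\cup\{i\}}$ are functions of $(\Omega,X_i)$, while $K_J$ and $F_{I\cup\{i\}}$ are functions of $(\Omega,Y_i)$. Evaluating them at $X_i=x$ and $Y_i=y$, set
\begin{align*}
Z_{xy}&=\bigoplus_\Omega\sqrt{\dP(\Omega)/p}\ \,\Gamma(F_I)\,\Phi\,\Gamma(K_J)^\dagger,\\
\tilde U_x&=\bigoplus_\Omega\sqrt{\dP(\Omega)/p}\ \,\Gamma(F_I)\,\Phi\,\Gamma(K_{J\cup\{i\}})^\dagger,\\
\tilde W_y&=\bigoplus_\Omega\sqrt{\dP(\Omega)/p}\ \,\Gamma(F_{I\cup\{i\}})\,\Phi\,\Gamma(K_J)^\dagger ,
\end{align*}
where the direct sums run over the values of $\Omega$. Only finitely many maps $\Gamma(\cdot)$ occur. Restricting to the spans of their ranges makes all three finite matrices of a common size.

Split $F_I=\sum_aF_{I,a}$ according to the value $a$ of the answer $a_i$. Each part is a function of $(\Omega,x)$. Let $\sM^x_a$ be the direct sum over $\Omega$ of the measurements supplied by \eqref{e:povm}, and define $\sN^y_b$ from $K_J$ in the same way. By \eqref{e:term} and the conditional independence of $X_I$ and $Y_J$,
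\begin{equation}\label{e:law}
\mu(x,y)\tr(Z_{xy}^\dagger\sM^x_aZ_{xy}\sN^y_b)=\dQ(X_i=x,Y_i=y,A_i=a,B_i=b).
\end{equation}
Under $\dQ$, the index $i$ is still uniform outside $S$ given $S$, the questions and the answers. Hence $\lambda=\E_\dQ[T']$.

It remains to bound the penalty. Note that $F_{I\cup\{i\}}=\E[F_I|\Omega,Y_i]$ and that $K_J$ is determined by $(\Omega,Y_i)$. Proposition~\ref{p:resolvent}, applied conditionally on $(\Omega,Y_i)$, gives
\begin{equation}\label{e:step}
p\,\E_\mu\|Z_{xy}-\tilde W_y\|^2\le\E\tr\big(\Phi^\dagger[\eta(F_I)-\eta(F_{I\cup\{i\}})]\Phi K_J\big).
\end{equation}
Given $(S,J)$, we can generate $(I,i)$ as follows. Draw a uniformly random list $i_1,\dots,i_{n/4}$ of distinct indices outside $S\cup J$, and put $I_k=\{i_1,\dots,i_k\}$. Then take $(I,i)=(I_k,i_{k+1})$ with $k$ uniform on $\{0,\dots,n/4-1\}$. Since $K_J$ does not depend on $k$, the right-hand side of \eqref{e:step} telescopes to
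\[
\frac4n\,\E\tr\big(\Phi^\dagger[\eta(F)-\eta(F_{I_{n/4}})]\Phi K_J\big).
\]
Here $\eta(F)\le0$ because $0\le F\le1$. For the other term, use the scalar inequality $-\eta(z)\le z\ln(1/p)+p$, which follows from $z\ln(p/z)\le p-z$. By \eqref{e:weight} and \eqref{e:bounds}, the last display is at most $(4/n)(p\ln(1/p)+p)$. The same argument applies with the players exchanged, so
\begin{equation}\label{e:close}
\max\big\{\E_\mu\|Z_{xy}-\tilde U_x\|^2,\ \E_\mu\|Z_{xy}-\tilde W_y\|^2\big\}\le\frac{4(1+\ln(1/p))}n .
\end{equation}

Finally, we normalize. Summing \eqref{e:law} over the answers gives $\mu(x,y)\|Z_{xy}\|^2=\dQ_{X_iY_i}(x,y)$. Therefore
\[
\E_\mu(\|Z_{xy}\|-1)^2=\sum_{x,y}\Big(\sqrt{\dQ_{X_iY_i}(x,y)}-\sqrt{\mu(x,y)}\Big)^2
\le D(\dQ_{X_iY_i}\|\mu)\le\frac2n\ln\frac1p .
\]
The last step uses convexity of divergence, its superadditivity with respect to the product measure $\mu^n$ given $S$, and $D(\dQ\|\dP)\le\ln(1/p)$.

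Let $U_x=\tilde U_x/\|\tilde U_x\|$, or any unit matrix if $\tilde U_x=0$, and define $W_y$ likewise. Then
\[
\|Z_{xy}-U_x\|\le2\|Z_{xy}-\tilde U_x\|+\big|\|Z_{xy}\|-1\big|,
\]
and similarly for $W_y$. Minkowski's inequality and \eqref{e:close} give $h\le(4+\sqrt2)^2(1+\ln(1/p))/n$, and $(4+\sqrt2)^2<30$. \qed

\section{Projection Games}\label{s:projection}
In a projection game, each triple $(x,y,a)$ has at most one answer $b$ with $V_{xy}(a,b)=1$. The rows of $V_{xy}$ are then standard basis vectors or zero, so $\gamma=1$. Products of predicates now cost nothing in factorization norm, and we can widen the gap $g$ before applying the Chebyshev polynomial.

\begin{corollary}\label{c:projection}
Let $G$ be a projection game or, more generally, a game with $\gamma=1$. Let $0<\delta\le\ep$ and $\nu=\max\{\delta,1-\rho^2\}$. For every $n\ge1$, every strategy for $G^n$ wins at least $(\omega^*(G)+\delta)n$ copies with probability at most
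\[
\exp\left(-10^{-9}\,\frac{\nu\,\delta^{5/2}}{\ep^{3/2}}\,n\right).
\]
In particular, $\omega^*(G^n)\le\exp(-10^{-9}\ep^2n)$.
\end{corollary}

\paragraph*{Proof of Corollary~\ref{c:projection}}
The derivation of \eqref{e:final} used no property of $f$ other than \eqref{e:f}. Take
\[
k=\lceil1/(2\ep)\rceil,\qquad f=(1-T_S)^k,\qquad b=(1-t_2)^k,\qquad g=(1-t_1)^k-(1-t_2)^k .
\]
By \eqref{e:algebra}, $\gamma_2(f)\le1$, so \eqref{e:f} holds. Since $t_2\le\ep$ and $(k-1)\ep\le1/2$,
\[
g\ge k(t_2-t_1)(1-t_2)^{k-1}\ge\frac1{2\ep}\cdot\frac{3\delta}{16}\cdot\frac12=\frac{3\delta}{64\,\ep}.
\]
Substituting this bound and $s=\ln7$ in \eqref{e:final} proves the first claim, and $\delta=\ep$ gives the second. \qed

\begin{remark}
Kempe and Regev~\cite{KR10} construct unique games over a fixed answer alphabet, with $\ep$ arbitrarily small, for which $\omega^*(G^n)\ge\exp(-O(\ep^2n))$ for all large $n$. Unique games are projection games. Thus \eqref{e:main2} is optimal up to the constant in the rate.
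\end{remark}

\section{Discussion}\label{s:discussion}
Theorem~\ref{t:single} and Proposition~\ref{p:round} reduce parallel repetition to a problem of approximation: find a function of small factorization norm that separates few losses from many. The dimension of the shared state and the sizes of the question sets play no part in that problem.

For general games, the optimal gap exponent is now known to lie in $[2,5/2]$, and we have not determined it. We do not expect a better filter alone to close this interval. For the predicate that rejects only $a=b=1$, recognizing that $k$ copies are all won is the set disjointness problem, whose approximate factorization norm is $\exp(\Theta(\sqrt k))$; see~\cite{Razb03,LS09} for the lower bound. This matches the square root gained above. It is evidence about the method only, and it does not show that $5/2$ is optimal for any game. We also do not claim that the threshold exponents are optimal when $\delta$ is much smaller than $\ep$.

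Our results concern finite-dimensional tensor-product strategies, and we have not treated commuting-operator strategies. The strategy built in the Appendix uses entanglement even when the strategy for $G^n$ is classical, so our bounds are in terms of the entangled gap only.

\appendix
\section*{Proof of Proposition~\ref{p:round}}
Fix a soft strategy with $\lambda\le\ep-\delta/2$. By the triangle inequality, $\E_\mu\|U_x-W_y\|^2\le4h$. We build one ordinary strategy for each term in the maximum defining $\nu$.

\subsection{The bound with $\nu=\delta$}
By padding, assume that all matrices are $d\times d$. Let $\theta=\sqrt\delta/4$. For $\sigma>0$, define the unit vector $w_\sigma\in L^2(\mathbb R)$ by
\[
w_\sigma(z)=(2\pi\theta^2)^{-1/4}\exp\big(-(z-\ln\sigma)^2/(4\theta^2)\big).
\]
Let $\mathcal L$ be the span of the $w_\sigma$ as $\sigma$ ranges over the nonzero singular values of all $U_x$ and $W_y$. This space is finite-dimensional. Let $\tau$ be the compression to $\mathcal L$ of multiplication by $e^{z-\theta^2/2}$. Gaussian integration gives
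\begin{equation}\label{e:gauss}
\|\tau w_\sigma\|^2\le e^{\theta^2}\sigma^2,\qquad
m(\sigma,\sigma'):=\langle w_\sigma,\tau w_{\sigma'}\rangle=\sqrt{\sigma\sigma'}\,\exp\Big(-\frac{\ln^2(\sigma/\sigma')}{8\theta^2}\Big).
\end{equation}
Set $m=0$ when either argument is zero. From $\sqrt{\sigma\sigma'}\,|\ln(\sigma/\sigma')|\le|\sigma-\sigma'|$ and $1-e^{-z^2}\le\min\{|z|,z^2\}$, we get, for all the singular values $\sigma,\sigma'\ge0$,
\begin{equation}\label{e:m}
|\sigma-m|\le\Big(1+\frac1{\sqrt8\,\theta}\Big)|\sigma-\sigma'|,\qquad
\sigma\sigma'-\frac{(\sigma-\sigma')^2}{4\theta^2}\le m^2\le\sigma\sigma' .
\end{equation}

Take full singular value decompositions $U_x=\sum_j\sigma_ju_jv_j^\dagger$ and $W_y=\sum_l\sigma'_lu'_lv_l'^\dagger$, and define the partial isometries
\[
O_x=\sum_{j:\,\sigma_j>0}u_j(v_j\otimes w_{\sigma_j})^\dagger,\qquad
O'_y=\sum_{l:\,\sigma'_l>0}(v'_l\otimes w_{\sigma'_l})v_l'^\dagger .
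\]
The players share many copies of the state proportional to $\Xi=1_d\otimes\tau$. On successive copies, Alice performs a two-outcome measurement whose accepting Kraus operator is $O_x$. On the first copy that she accepts, she measures $\sM^x$ and answers. Bob does the same with $O'_y$ and $\sN^y$. A player who accepts no copy answers arbitrarily.

Fix $(x,y)$. If both players accept a copy, its unnormalized state is
\[
\Lambda=O_x\Xi O'_y=\sum_{j,l}m(\sigma_j,\sigma'_l)\,\langle v_j,v'_l\rangle\,u_jv_l'^\dagger .
\]
To compare $\Lambda$ with $U_x$, write $o_{jl}=|\langle v_j,v'_l\rangle|^2$, which is a doubly stochastic matrix, and put
\[
\Delta=\sum_{j,l}o_{jl}(\sigma_j-\sigma'_l)^2=2-2\sum_{j,l}o_{jl}\sigma_j\sigma'_l .
\]
By the inequality of arithmetic and geometric means,
\[
2\operatorname{Re}\tr(U_x^\dagger W_y)\le\sum_{j,l}\sigma_j\sigma'_l\big(|\langle u_j,u'_l\rangle|^2+o_{jl}\big)\le1+(1-\Delta/2).
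\]
Thus $\Delta\le2\|U_x-W_y\|^2$, which is the Araki--Yamagami inequality~\cite{AY81}. Expanding $U_x$ in the orthonormal matrices $u_jv_l'^\dagger$ and using \eqref{e:m} with $\theta\le1$, we obtain
\begin{equation}\label{e:Lambda}
\|\Lambda-U_x\|\le\frac{2\|U_x-W_y\|}\theta,\qquad
0\le1-\|\Lambda\|^2\le\frac{3\|U_x-W_y\|^2}{2\theta^2}.
\end{equation}

Measured in units of $\|\Xi\|^{-2}$, the probability that both players accept a given copy is $\|\Lambda\|^2$. By \eqref{e:gauss}, the probabilities $\|O_x\Xi\|^2$ and $\|\Xi O'_y\|^2$ that each player accepts lie in $[1,e^{\theta^2}]$. The probability that at least one accepts is therefore positive and at most $1+\zeta$, where
\[
\zeta=2(e^{\theta^2}-1)+1-\|\Lambda\|^2\ge0 .
\]
The players win whenever the first copy accepted by either of them is accepted by both and yields winning answers. As the number of copies grows, the probability of this event converges to a limit of at least
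\[
\frac{\|\Lambda\|^2-L_{xy}(\Lambda)}{1+\zeta}\ge\|\Lambda\|^2-L_{xy}(\Lambda)-\zeta .
\]
By \eqref{e:Lambda}, the limiting probability of losing on $(x,y)$ is at most
\[
L_{xy}(\Lambda)+3\|U_x-W_y\|^2/\theta^2+4\theta^2 .
\]

Now average over $\mu$. By \eqref{e:seminorm}, \eqref{e:Lambda} and Minkowski's inequality, $\sqrt{\E_\mu L_{xy}(\Lambda)}\le\sqrt\lambda+5\sqrt h/\theta$. Every finite number of copies gives an ordinary strategy, so
\[
\ep\le\lambda+\frac{10\sqrt{\lambda h}}\theta+\frac{37h}{\theta^2}+4\theta^2 .
\]
With $\theta^2=\delta/16$ and $\lambda\le\ep-\delta/2$, this gives
\[
\delta/4\le40\sqrt{\ep h/\delta}+592\,h/\delta .
\]
If $h<10^{-5}\delta^3/\ep$, the right-hand side is less than $0.14\,\delta$, which is impossible. Hence $h\ge10^{-5}\delta^3/\ep$.

\subsection{The bound with $\nu=1-\rho^2$}
Here we use the usual argument for expanding question graphs (cf.~\cite{DSV15}). Let $\bar U_C=\E[U_X|C]$. Applying \eqref{e:rho} to the real and imaginary parts of each entry of $U_X-\bar U_C$ gives
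\[
4h\ge\E\|U_X-W_Y\|^2\ge\E\big\|U_X-\E[U_X|Y]\big\|^2\ge(1-\rho^2)\,\E\|U_X-\bar U_C\|^2 .
\]
Let $\Psi_C=\bar U_C/\|\bar U_C\|$, or any unit matrix if $\bar U_C=0$. Since $U_X$ is a unit matrix, $\|U_X-\Psi_C\|\le2\|U_X-\bar U_C\|$.

The players share one state $\Psi_C$ for each component, and apply $\sM^x$ and $\sN^y$ to the state of the component containing their questions. By \eqref{e:seminorm},
\[
\sqrt\ep\le\sqrt\lambda+5\sqrt{h/(1-\rho^2)} .
\]
Since $\sqrt\ep-\sqrt\lambda\ge\delta/(4\sqrt\ep)$, we conclude that $h\ge(1-\rho^2)\delta^2/(400\,\ep)$. \qed

\end{document}
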